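\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,fullpage}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\pa}{\partial}
\newcommand{\loc}[1]{\langle #1\rangle}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Corner formation for Euler vortex patches]{Finite-time corner formation for Euler vortex patches and the sharp threshold for global regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study vortex patches for the incompressible Euler equations in $\R^2$ whose tangent has modulus of continuity $\mu(r)=e^{-\gamma(\log(1/r))}$, with $\gamma$ concave and growing faster than a logarithm. The corresponding class of patches is always locally well-posed. We prove that it is globally well-posed if and only if $\int_1^\infty\gamma(s)s^{-2}\,ds=\infty$. When this integral converges, we construct a single simply connected patch whose boundary is $C^{1,\mu}$ up to a finite time, at which it forms two corners. This happens already for $\mu(r)=r^{1/(\log\log(1/r))^2}$. Thus Chemin's global regularity theorem fails just below the H\"older scale, and for the two-dimensional Euler equations local well-posedness does not imply global well-posedness, even with bounded vorticity and no boundary.
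\end{abstract}

\maketitle

\section{Introduction}

This paper deals with the Cauchy problem for the vorticity of a planar ideal fluid,
\begin{equation}\label{euler}
\pa_t\omega+u\cdot\nabla\omega=0,\qquad u=K*\omega,\qquad K(x)=\frac{x^\perp}{2\pi|x|^2}.
\end{equation}
By Yudovich's theorem \cite{Y}, each $\omega_0\in L^1\cap L^\infty(\R^2)$ generates a unique global solution in this class. The velocity is log-Lipschitz, and $\omega$ is carried by its flow $\Phi_t$. If $\omega_0=1_{\Omega_0}$, then $\omega(t)=1_{\Omega(t)}$ with $\Omega(t)=\Phi_t(\Omega_0)$, and the solution is called a \emph{vortex patch}.

\subsection{Local and global well-posedness}

In the classical settings where \eqref{euler} propagates some regularity for a short time, it does so forever. For H\"older and subcritical Sobolev vorticities, this follows from the logarithmic inequality behind the Beale--Kato--Majda criterion \cite{BKM}. For critical Besov spaces, it is due to Vishik \cite{V} and to Hmidi and Keraani \cite{HK}. Most recently, Danchin and Jeong \cite{DJ} showed that the local solutions of Cozzi and Harrison with vorticity in $W^{2,1}$ are global. They also recorded the general expectation that, in the plane, local well-posedness should always extend to all times.

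The known negative results do not contradict this. In \cite{BL,BGZ}, regularity is lost instantly, so there is no local theory. The finite-time singularities of \cite{EMS} involve unbounded vorticity, and those of \cite{KZ} occur in a domain with cusps.

\subsection{Singularities of vortex patches}

Majda \cite{M} suggested in 1986 that the boundary of a regular patch may become singular in finite time. Chemin \cite{Ch} proved that this never happens for $C^{1,\alpha}$ boundaries with $0<\alpha<1$; other proofs are in \cite{BC,Se}. Patch singularities were later found by Kiselev, Ryzhik, Yao and Zlato\v s \cite{KRYZ}, but for a more singular velocity law and along a wall. For \eqref{euler}, Kiselev and Luo \cite{KL} showed that $C^2$ regularity may be lost instantly, while the boundary of course remains $C^{1,\alpha}$.

Patches that are singular from the start have also been studied. Danchin \cite{D} proved that cusps persist. Corners were investigated in \cite{CS,CD} and by Elgindi and Jeong \cite{EJ1,EJ2}, and Elgindi and Jo \cite{EJo} proved that acute corners turn instantly into cusps. We know of no earlier example of an Euler patch that starts in a locally well-posed class of $C^1$ curves and ceases to be $C^1$ at a positive time.

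\subsection{The space \protect\boldmath$B_\mu$}

Throughout, $\gamma:[0,\infty)\to[0,\infty)$ is a concave $C^1$ function with
\begin{equation}\label{gamma}
\gamma(0)=0,\qquad 0<\gamma'\le\tfrac12,\qquad \lim_{s\to\infty}\gamma(s)/\log s=\infty.
\end{equation}
We set $\mu(r)=e^{-\gamma(\log(1/r))}$ for $r\le1$ and $\mu(r)=1$ for $r\ge1$. Linear $\gamma$ give H\"older moduli, and every positive power of $\mu$ is a Dini modulus. Let $C^\mu$ be the space of bounded functions with modulus of continuity $O(\mu)$. With the usual inhomogeneous Littlewood--Paley operators $\Delta_j$, $S_j$ (see \cite{BCD}), define
\[
\|f\|_{B_\mu}=\sup_{j\ge-1}\ \|\Delta_jf\|_{L^\infty}/\mu(2^{-j}).
\]
It follows from \eqref{gamma} that $C^\mu\subset B_\mu\subset C^{\mu^\kappa}$ for all $0<\kappa<1$.

We say that a bounded domain is \emph{$\mu$-regular} if it equals $\{\varphi>0\}$, where $\varphi$ is a negative constant near infinity, $\nabla\varphi\in B_\mu$, and $\nabla\varphi\ne0$ on $\{\varphi=0\}$. A Jordan domain of class $C^{1,\mu}$, meaning that its unit tangent is in $C^\mu$, is $\mu$-regular. Conversely, a $\mu$-regular domain is of class $C^{1,\mu^\kappa}$ for all $\kappa<1$.

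\subsection{Main results}

We begin with the well-posedness statement.

\begin{thm}\label{thm1}
Let $\Omega_0=\{\varphi_0>0\}$ be $\mu$-regular, and let $\varphi(t)=\varphi_0\circ\Phi_t^{-1}$. There is $T>0$ such that
\[
\nabla u\in L^\infty([0,T]\times\R^2)\quad\text{and}\quad\nabla\varphi\in L^\infty(0,T;B_\mu),
\]
and $\Omega(t)$ is $\mu$-regular for $t\in[0,T]$. This holds for every $T>0$ if
\begin{equation}\label{osgood}
\int_1^\infty\frac{\gamma(s)}{s^2}\,ds=\infty.
\end{equation}
\end{thm}

Our main result is that \eqref{osgood} is also necessary.

\begin{thm}\label{thm2}
Assume that \eqref{osgood} fails, and let $\varepsilon>0$. There exist $T\in(0,\infty)$, a centrally symmetric Jordan domain $\Omega_0$, and two boundary particles $\pm P(t)$ with the following properties.
\begin{enumerate}
\item[(i)] For $0\le t<T$, the curve $\pa\Omega(t)$ is of class $C^{1,\mu}$, uniformly on compact subintervals of $[0,T)$.
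\item[(ii)] We have $\|\nabla u(t)\|_{L^\infty}\to\infty$ as $t\to T$, and $\int_0^T\|\nabla u\|_{L^\infty}\,dt=\infty$.
\item[(iii)] The domain $\Omega(T)$ is Lipschitz, is of class $C^{1,1/2}$ away from $\pm P(T)$, and has corners at $\pm P(T)$. Namely, near each of these points it contains a sector of opening $\frac\pi2-\varepsilon$ and is contained in a sector of opening $\frac\pi2+\varepsilon$, both with that point as vertex.
\end{enumerate}
\end{thm}

For instance, if $\mu(r)=r^{1/(\log\log(1/r))^b}$ for small $r$, then all $\mu$-regular patches stay regular when $0<b\le1$, and corners can form when $b>1$.

Here is the mechanism. A boundary that looks like a right angle at all scales between $1$ and $e^{-N}$ creates a strain of size $N$ at smaller scales \cite{BaC}. This strain compresses one side of the angle and stretches the other. Suppose that below the scale $e^{-N}$ the boundary is nearly straight, is aligned with the compressed side, and bends by $e^{-\gamma(s)}$ at scale $e^{-s}$. The strain amplifies the bend, which becomes a right angle once $\int N\,dt$ is comparable to $\gamma(s)$. Therefore $\frac d{dt}\gamma(N)\approx N$, and $N$ becomes infinite in finite time exactly when \eqref{osgood} fails.

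The difficulty is that the compressed side must stay aligned with an unstable direction at every scale, and no symmetry or wall holds it there. We therefore prescribe that side at the \emph{final} time, and we prescribe the other side at the moment when it turns. Each boundary particle is then followed in the direction of time in which it is stable. The solution, together with its initial datum, is obtained from Schauder's theorem.

\subsection{Further remarks and open problems}

The proof of Theorem \ref{thm1} adapts Chemin's striated regularity \cite{Ch}, the geometric lemma of Bertozzi and Constantin \cite{BC}, and a composition lemma of Vishik \cite{V}. In the proof of Theorem \ref{thm2}, the splitting of the velocity into a cumulative strain and a bounded remainder follows an idea of Kiselev and \v Sver\'ak \cite{KS}. The scale-by-scale description of a corner by two angles goes back to \cite{EJ2,EJo}, where the corner is present initially. Imposing conditions at different times on stable and unstable components is the principle of the Lyapunov--Perron method.

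Since \eqref{euler} is reversible, Theorem \ref{thm2} also gives a patch whose corners disappear instantly. For smooth vorticity the solution is global, and the largest possible growth is double exponential; see \cite{KS} and, on the whole plane, \cite{CZ}.

We do not prove that the final angle is exactly $\pi/2$. We also leave open whether corner formation can be stable under perturbation, and what the boundary looks like after time $T$.

\subsection*{Organization of the paper}
Theorem \ref{thm1} is proved in Section \ref{s:wp}, and Theorem \ref{thm2} in Section \ref{s:corner}. The two sections are independent. The Appendix contains the estimates on the boundary velocity used in Section \ref{s:corner}.

\section{Propagation of regularity}\label{s:wp}

We first replace $K$ by $S_nK$ in \eqref{euler}. The modified problem has a global patch solution with smooth flow, and we estimate it uniformly in $n$. In this section, constants depend on $\gamma$ and $\varphi_0$. Put
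\[
X=\nabla^\perp\varphi,\qquad U(t)=\int_0^t(1+\|\nabla u\|_{L^\infty})\,d\tau,\qquad \mu_j=\mu(2^{-j}).
\]
Then $\pa_tX+u\cdot\nabla X=X\cdot\nabla u$ and $\mu_{j+1}\le\mu_j\le\sqrt2\,\mu_{j+1}$. The maps $\Phi_t^{\pm1}$ are $e^U$-Lipschitz. Hence $|X|\ge e^{-U}/C$ on $\pa\Omega(t)$, and
\begin{equation}\label{length}
|\nabla\omega|(B(x,r))\le Ce^{2U}r\quad\text{for all }x\text{ and }r.
\end{equation}

\subsubsection*{Bounding $X\cdot\nabla u$}
We claim that
\begin{equation}\label{Xu}
\|X\cdot\nabla u\|_{B_\mu}\le C(U'+U)\|X\|_{B_\mu}.
\end{equation}
The blocks with $j<10$ are controlled by $\|X\|_{L^\infty}\|\nabla u\|_{L^\infty}$, so let $j\ge10$. Since $X\omega=\nabla^\perp\max(\varphi,0)$ is divergence free, we have $X\cdot\nabla u=\sum_k[X^k,\cT_k]\omega$, where $\cT_k$ is convolution with $\pa_kS_nK$. We drop the index $k$. By Bony's decomposition, $\Delta_j[X,\cT]\omega$ is the image under $\Delta_j$ of a signed sum of the terms
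\begin{gather*}
[S_{l-1}X,\cT]\Delta_l\omega,\qquad \Delta_lX\,S_{l-1}\cT\omega,\qquad \cT(\Delta_lX\,S_{l-1}\omega)\qquad(|l-j|\le4),\\
\Delta_lX\,\widetilde\Delta_l\cT\omega,\qquad \cT(\Delta_lX\,\widetilde\Delta_l\omega)\qquad(l\ge j-3),
\end{gather*}
with $\widetilde\Delta_l=\Delta_{l-1}+\Delta_l+\Delta_{l+1}$. Localized at frequency $2^l$, the operator $\cT$ has a kernel bounded by $C\rho_l$, where $\rho_l(x)=2^{2l}(1+2^l|x|)^{-4}$. So the first term is at most $C2^{-l}\|\nabla S_{l-1}X\|_{L^\infty}\le C\mu_j\|X\|_{B_\mu}$. The next two are at most $CU'\mu_j\|X\|_{B_\mu}$.

The last two terms require \eqref{length}. The function $|\widetilde\Delta_l\omega|+|\widetilde\Delta_l\cT\omega|$ is bounded both by $C$ and by $C2^{-l}\rho_l*|\nabla\omega|$. Moreover $\rho_j*\rho_l\le C\rho_j$ and $\rho_j*|\nabla\omega|\le Ce^{2U}2^j$. Their total contribution is thus at most
\[
C\mu_j\|X\|_{B_\mu}\sum_{l\ge j-3}\min(1,e^{2U}2^{j-l})\le C(1+U)\mu_j\|X\|_{B_\mu}.
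\]
This proves \eqref{Xu}.

\subsubsection*{Bounding $X$}
Vishik's lemma \cite{V} (see also \cite{HK}) states that if $\psi$ preserves measure and $\psi^{\pm1}$ are $\lambda$-Lipschitz, then
\[
\|\Delta_j((\Delta_lf)\circ\psi)\|_{L^\infty}\le C\lambda\,2^{-|j-l|}\|\Delta_lf\|_{L^\infty}.
\]
Consequently $\|f\circ\psi\|_{B_\mu}\le C\lambda\|f\|_{B_\mu}$. Duhamel's formula and \eqref{Xu} give
\[
e^{-U(t)}\|X(t)\|_{B_\mu}\le C+C\int_0^t(U'+U)e^{-U}\|X\|_{B_\mu}\,d\tau.
\]
By Gr\"onwall's lemma, $\|X(t)\|_{B_\mu}\le Ce^{C(1+t)U(t)}$.

\subsubsection*{Bounding $\nabla u$}
Fix $x\notin\pa\Omega(t)$. Let $x_0$ be a nearest boundary point, $d=|x-x_0|$, and $\Pi=\{z:\nabla\varphi(x_0)\cdot(z-x_0)>0\}$. The sets $\Omega(t)$ and $\Pi$ agree in $B(x,d)$. For $r\ge d$, Taylor's formula and the embedding $B_\mu\subset C^{\mu^{1/2}}$ show that their symmetric difference meets $B(x,r)$ in a set of area at most
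\[
Cr^2\min\bigl(1,M\mu(r)^{1/2}\bigr),\qquad M=Ce^{C(1+t)U}.
\]
The principal value of $\nabla K(x-\cdot)$ over $\Pi\cap B(x,1)$ is bounded. Indeed, $\nabla K$ is even with zero mean on circles, and $\Pi\cap\pa B(x,r)$ differs from a half circle by an angle $O(d/r)$. Summing over dyadic annuli and using that $S_n$ is bounded on $L^\infty$, we get
\[
\|\nabla u\|_{L^\infty}\le C+C\int_0^\infty\min\bigl(1,Me^{-\gamma(s)/2}\bigr)\,ds\le C+C\gamma^{-1}(4\log M),
\]
because $e^{-\gamma/4}$ is integrable. Hence
\[
U'\le C+C\gamma^{-1}\bigl(C(1+t)(1+U)\bigr).
\]
This bounds $U$ and $U'$ for a positive time independent of $n$. It bounds them on every finite interval if $\int^\infty dv/\gamma^{-1}(v)=\int^\infty\gamma'(s)s^{-1}ds$ diverges. After an integration by parts, this is \eqref{osgood}.

Finally, let $n\to\infty$. Along a subsequence, the flows and their inverses converge locally uniformly, the vorticities converge in $L^1$, and the velocities converge uniformly. The limit solves \eqref{euler}, so it is Yudovich's solution, and it inherits all the above bounds. Theorem \ref{thm1} is proved.

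\section{Formation of corners}\label{s:corner}

We identify $\R^2$ with $\mathbb C$, and fix a smooth nondecreasing function $\chi$ equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. We write $\loc{f}_s=\|f\|_{C^{1/2}([s-1,s+1])}$. Primes denote derivatives in $s$. The letter $C$ now stands for absolute constants.

\subsection{The equation for the boundary}

The velocity generated by a Lipschitz Jordan domain $\Omega$ is
\begin{equation}\label{contour}
u_\Omega(z)=-\frac1{2\pi}\oint_{\pa\Omega}\log|z-\zeta|\,d\zeta,
\end{equation}
and $u_{\lambda\Omega}(\lambda z)=\lambda u_\Omega(z)$ for complex $\lambda\neq0$. We look for centrally symmetric domains $\Omega_t$, with $\pm1\in\pa\Omega_t$, whose boundaries are transported by
\[
v(t,z)=u_{\Omega_t}(z)-u_{\Omega_t}(1)z.
\]
Given such a family, let $\dot P=u_{\Omega_t}(1)P$ and $P(0)=1$. The boundary of $\Omega(t)=P(t)\Omega_t$ is then transported by $u_{\Omega(t)}$. The flow of this field consists of homeomorphisms of the plane, so $1_{\Omega(t)}$ is the Yudovich solution.

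We use coordinates that are logarithmic and polar near $\pm1$. For $Z=s+i\vartheta$ with $s\ge0$ and $|\vartheta|\le7\pi/8$, let
\[
\Psi(Z)=1-\frac{2e^{-Z}}{1+(1-\chi(s+2-s_*))e^{-Z}},
\]
and extend $\Psi$ as an odd map. Thus $\Psi=\tanh(Z/2)$ for $|s|\le s_*-1$, and $\Psi=1-2e^{-Z}$ for $s\ge s_*$. We fix $s_*$ so large that $\Psi$ is a smooth embedding of the strip.

A \emph{profile} is a function $h:\R\to[\frac\pi8,\frac{7\pi}8]$ with $\loc{h'}_s\le1$ for all $s$. Put $h_+(s)=h(s)$ and $h_-(s)=-h(-s)$, and associate with $h$ the centrally symmetric Jordan domain
\[
\Omega_h=\Psi(\{h_-(s)<\vartheta<h_+(s)\}).
\]
Let $\cF(s)=V(s)+iR(s)$ be the value at $s+ih(s)$ of the pull-back of $v$ by $\Psi$. The boundary of $\Omega_{h(\cdot,t)}$ is transported by $v$ as soon as
\begin{equation}\label{heq}
\pa_th+V\pa_sh=R.
\end{equation}
On the two branches issuing from the point $1$, the pull-back equals $\cF_+(s)=\cF(s)$ and $\cF_-(s)=-\cF(-s)$. We write $V_\pm=\re\cF_\pm$. For $s\ge0$, set
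\[
a=h_+-\frac\pi4,\qquad b=h_-+\frac\pi4,\qquad \delta=a-b-\frac\pi2,\qquad
\cS(s)=\frac1{4\pi}\int_0^s\chi\,(e^{2ia}+e^{2ib})\,d\sigma,
\]
and let $\cS=0$ for $s\le0$. The boundary looks like a right angle at scales where $a=b=0$, and like a straight line at scales where $\delta=0$. Define $\cR_\pm$ by
\begin{equation}\label{split}
\cF_\pm=ie^{2ih_\pm}\overline{\cS}+\cR_\pm.
\end{equation}
The next lemma is proved in the Appendix.

\begin{lem}\label{l:vel}
Let $h$ be a profile.
\begin{enumerate}
\item[(a)] Let $\beta:[0,\infty)\to(0,1]$ satisfy $\beta(0)=1$ and $|(\log\beta)'|\le\frac14$. Assume that $|\delta(s)|\le3\beta(s)$ and $\loc{h'}_{\pm s}\le\beta(s)$ for $s\ge0$; this is always true for $\beta\equiv1$. Then, for $s\ge0$,
\[
|\cR_\pm(s)|\le C,\qquad |\cR_+(s)-\cR_-(s)|+\loc{\cR_\pm'}_s+\loc{\cS'}_s\le C\beta(s).
\]
\item[(b)] If $\tilde h$ is another profile and $e=\sup_\sigma|h(\sigma)-\tilde h(\sigma)|/(1+|\sigma|)$, then
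\[
|\cF(s)-\widetilde\cF(s)|+|\cS(|s|)-\widetilde\cS(|s|)|\le C(1+|s|)^{3/2}e^{1/2}.
\]
\end{enumerate}
\end{lem}

\subsection{A compact convex set of moving boundaries}

Assume from now on that \eqref{osgood} fails. With a fixed mollifier $\varrho\ge0$ supported in $(0,1)$, set
\[
g(s)=2\sqrt s+100\int_0^1\gamma(s+\sigma)\varrho(\sigma)\,d\sigma.
\]
Then $g'$ decreases to zero, and
\begin{equation}\label{g}
g\ge100\gamma+2\sqrt s,\quad g'\ge s^{-1/2},\quad |g''(s)|\le Cg'(s-1)\ \ (s\ge2),\quad \int_1^\infty\frac{g'(s)}s\,ds<\infty.
\end{equation}
We use three parameters. First $\eta\in(0,\varepsilon/3)$ is chosen small, then $s_1$ is chosen large depending on $\eta$ and $g$, and finally $N_0$ is chosen large depending on all of these. Define
\[
\tau(s)=\int_{N_0}^s\frac{g'(\sigma)}\sigma\,d\sigma,\qquad T=\tau(\infty),\qquad N=\tau^{-1}:[0,T]\to[N_0,\infty].
\]
Thus $\frac d{dt}g(N(t))=N(t)$. The scale $e^{-s}$ will turn into a right angle at time $\tau(s)$. For $s\ge0$, let
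\[
w(s,t)=\begin{cases}\exp\bigl(-\frac1{100}s(t-\tau(s))\bigr),&s\le N(t),\\[2pt]
\exp\bigl(-\frac1{100}(g(s)-g(N(t)))\bigr),&s\ge N(t),\end{cases}
\qquad
\beta(s,t)=\begin{cases}1,&s\le N(t),\\ w(s,t),&s\ge N(t),\end{cases}
\]
and
\[
m(s,t)=\min(s,N(t)),\qquad\theta(s)=\eta\bigl(2-(1+s)^{-1/4}\bigr).
\]
We extend $\beta$ and $m$ evenly in $s$.

Let $\cE$ be the set of functions $h:\R\times[0,T]\to[\frac\pi8,\frac{7\pi}8]$ satisfying the following conditions, where $s\geq0$ in the first three:
\begin{align}
|b(s,t)|&\le\theta(s),\tag{E1}\\
|a(s,t)|&\le\theta(s)+w(s,t)\quad\text{if }s\le N(t),\tag{E2}\\
|\delta(s,t)|&\le2w(s,t)\quad\text{if }s\ge N(t),\tag{E3}\\
\loc{h'(\cdot,t)}_s&\le\eta\beta(s,t),\tag{E4}\\
|h(s,t)-h(s,t')|&\le C_1(1+|s|)|t-t'|.\tag{E5}
\end{align}
Here $C_1$ is a large absolute constant. The set $\cE$ is convex, and it is compact for locally uniform convergence. It is not empty, since it contains the function given by $b=0$ and $a=\frac\pi2\chi(g(s)-g(N(t)))$. Lemma \ref{l:vel}(a) applies to every $h(\cdot,t)$ with the weight $\beta(\cdot,t)$.

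The next lemma shows that the strain is strong. It also shows that its direction lies strictly inside the range allowed by (E1), which is the reason why $\theta$ increases with $s$.

\begin{lem}\label{l:strain}
Let $h\in\cE$ and $\Lambda=|\cS|$. For $s\ge s_1$, we can write $\cS=\Lambda e^{2i\alpha}$ with
\[
\frac m{10}\le\Lambda\le m,\qquad|\alpha|\le\theta(s)-c\eta m^{-1/4},
\]
where $c>0$ is absolute.
\end{lem}

\begin{proof}
We have $t\ge\tau(m)$. For $\sigma\le m$, it follows from \eqref{g} that
\[
\sigma(t-\tau(\sigma))\ge2\sigma(\sigma^{-1/2}-m^{-1/2})\ge\sqrt\sigma\,(m-\sigma)/m.
\]
For $\sigma\ge N$, we have $g(\sigma)-g(N)\ge2(\sqrt\sigma-\sqrt N)$. Hence $\int_0^sw(\sigma,t)\,d\sigma\le C\sqrt m$.

Let $\hat a$ be the point of $[-\theta,\theta]$ nearest to $a$. Since $|e^{2ia}+e^{2ib}|\le2|\delta|$, conditions (E2) and (E3) give
\[
\cS=\frac1{4\pi}\int_0^m(e^{2i\hat a}+e^{2ib})\,d\sigma+O(\sqrt m).
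\]
As $\theta\le2\eta$ and $m\ge s_1$, this yields the bounds on $\Lambda$ and shows that $\re\cS>0$. It also yields
\[
\pm\im\bigl(e^{\mp2i\theta(m)}\cS\bigr)\le-\frac1{2\pi}\int_0^m\sin2(\theta(m)-\theta(\sigma))\,d\sigma+C\sqrt m\le-2c\eta m^{3/4}.
\]
Dividing by $\Lambda\le m$, we obtain $|\alpha|\le\theta(m)-c\eta m^{-1/4}$.
\end{proof}

\subsection{The fixed point map}

Set
\[
L=g'(N_0/2)^{-1/2},\qquad\nu=T+L^{-1}.
\]
Then $L\le N_0^{1/4}$, and $\nu\to0$ as $N_0\to\infty$. We prescribe the value $h_*(s)$ on the curve $t=\Sigma(s)$, where
\[
\Sigma(s)=T\chi(1-s)+\chi(s+1-N_0)\tau(s),\qquad h_*(s)=\frac\pi4+\frac\pi4\,\chi\Bigl(2+\frac{s-N_0}L\Bigr).
\]
The second term of $\Sigma$ is understood to vanish for $s\le N_0$. So $\Sigma=T$ for $s\le-1$, $\Sigma=0$ on $[0,N_0]$, and $\Sigma=\tau$ for $s\ge N_0+1$. Also $h_*=\frac\pi4$ for $s\le N_0-L$, and $h_*=\frac\pi2$ for $s\ge N_0$. From \eqref{g} we get
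\begin{equation}\label{data}
0\le\Sigma\le T,\qquad(1+|s|)(|\Sigma'|+|\Sigma''|)+|h_*'|+|h_*''|\le C\nu,
\end{equation}
and
\begin{equation}\label{wbig}
w\ge0.9\quad\text{if } s\ge N_0-L\ \text{ and }\ \Sigma(s)\le t\le\max(\tau(s),0).
\end{equation}

Fix $h\in\cE$, and compute $V,\cS,\cR_\pm$ from $h$. For $s\ge0$ and $H\in\R$, let
\[
\cG(\pm s,t,H)=\pm\im\bigl(ie^{\pm2iH}\overline{\cS(s,t)}+\cR_\pm(s,t)\bigr).
\]
Then $\cG(s,t,h(s,t))=R(s,t)$ by \eqref{split}, and $\cG=R$ for $|s|\le1$. We define $H(s,t)$ as the solution of
\begin{equation}\label{Heq}
\pa_tH+V\pa_sH=\cG(s,t,H),\qquad H(s,\Sigma(s))=h_*(s).
\end{equation}
This problem is solved by characteristics. By Lemma \ref{l:vel} and (E5), the functions $V$ and $\cG$ are continuous, locally $C^{1,1/2}$ in $s$, and bounded by $C(1+|s|)$. So the characteristics $\dot s=V(s,t)$ exist on $[0,T]$, and $1+|s|$ varies along each of them by a factor at most $2$. By \eqref{data}, $|\Sigma'V|\le\frac12$. Hence $t-\Sigma(s(t))$ increases, and each characteristic meets the curve $t=\Sigma(s)$ at exactly one time $t_*$. Thus $H$ is well defined and of class $C^1$.

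\begin{prop}\label{p:map}
The map $h\mapsto H$ sends $\cE$ continuously into itself.
\end{prop}

The rest of this subsection proves Proposition \ref{p:map}. For $s\ge0$, write
\[
A(s)=H(s)-\frac\pi4,\qquad B(s)=\frac\pi4-H(-s),\qquad D=A-B-\frac\pi2.
\]
Call a characteristic \emph{low} if it meets $\{|s|\le s_1\}$. A low characteristic stays in $\{|s|\le3s_1\}$, so $|H-\frac\pi4|\le Cs_1T\le\eta$ on it. This gives (E1) and (E2) there.

On the other characteristics, Lemma \ref{l:strain} applies. After reflecting those with $s<0$, we have
\begin{align}
\dot A&=-\Lambda\sin2(A-\alpha)+\im\cR_+\quad\text{along }\dot s=V_+,\label{A}\\
\dot B&=\Lambda\sin2(B-\alpha)+\im\cR_-\quad\text{along }\dot s=V_-.\label{B}
\end{align}
Here $|V_\pm|\le\Lambda+C\le2m$. In addition, $|\pa_t\log w|=m/100$, and for $s\ge s_1$ we have
\[
100\,|\pa_s\log w|\le g'(s_1)+\int_{s_1}^\infty\frac{g'(\sigma)}\sigma\,d\sigma\le\frac12.
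\]
Therefore, along these characteristics,
\begin{equation}\label{slow}
|\dot\theta|\le C,\qquad\Bigl|\frac d{dt}\log w\Bigr|\le\frac m{50},\qquad\Bigl|\frac d{dt}\log\beta\Bigr|\le\frac m{50}.
\end{equation}
We take $s_1$ so large that $\Lambda\,c\eta m^{-1/4}$ exceeds each absolute constant with which it is compared below.

\subsubsection*{Bounding $B$}
Here $t_*=T$ and $B(t_*)=0$. If $B=\theta$ at some time, then \eqref{B} and Lemma \ref{l:strain} give
\[
\dot B\ge\Lambda\,c\eta m^{-1/4}-C>\dot\theta.
\]
Likewise $\dot B<-\dot\theta$ if $B=-\theta$. So $B$ cannot leave $[-\theta,\theta]$ as $t$ decreases from $T$. This proves (E1).

\subsubsection*{Bounding $A$}
At time $t_*$ we have $0\le A\le\frac\pi4$, and $A\le w$ by \eqref{wbig}. By \eqref{A},
\begin{equation}\label{cross}
\dot A\le-\Lambda/2\quad\text{whenever}\quad\tfrac\pi{10}\le A\le\tfrac\pi2-\tfrac\pi{10}.
\end{equation}
Consider first $t\ge t_*$. Then $A\le\frac\pi4$ by \eqref{cross}, and $A\ge-\theta$ by the argument used for $B$, with time reversed. If $A=\theta+w$ at some time, then $0<A-\alpha\le\frac\pi4+2\eta$, so $\sin2(A-\alpha)\ge A-\alpha$. Using \eqref{slow}, we find
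\[
\dot A\le-\Lambda\bigl(w+c\eta m^{-1/4}\bigr)+C<\dot\theta+\dot w.
\]
Hence
\begin{equation}\label{after}
-\theta\le A\le\min\bigl(\tfrac\pi4,\theta+w\bigr)\qquad\text{for }t\ge t_*.
\end{equation}
This proves (E2), because $s\le N(t)$ implies $t\ge\Sigma(s)$.

Times $t<t_*$ occur only when $A(t_*)=\frac\pi4$. By \eqref{cross}, and since $\dot A>\dot\theta$ whenever $A=\frac\pi2+\theta$, we get
\begin{equation}\label{before}
\tfrac\pi4\le A\le\tfrac\pi2+\theta\qquad\text{for }t<t_*.
\end{equation}
In particular, $\frac\pi8\le H\le\frac{7\pi}8$ everywhere.

\subsubsection*{Bounding $H'$ in $L^\infty$}
Along a characteristic, $p=H'$ satisfies
\begin{equation}\label{p}
\dot p=-dp+f,\qquad d=V'-\pa_H\cG,\qquad f=\pa_s\cG,
\end{equation}
with $\cG$ evaluated at $H$. Lemma \ref{l:vel} and (E4) give $|f|\le C\beta$ and $|V'|\le2\eta\Lambda+C$. We claim that if $t'$ lies between $t_*$ and $t$, and if $d_1$ is any function with $|d_1-d|\le2\eta\Lambda+C$, then
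\begin{equation}\label{damp}
\exp\Bigl(-\int_{t'}^td_1\Bigr)\le C\exp\Bigl(-\frac1{10}\Bigl|\int_{t'}^tm\Bigr|\Bigr).
\end{equation}
On low characteristics this is clear, since $s_1T$ is small. For $s<-s_1$, we have $t\le t_*$ and $-\pa_H\cG=-2\Lambda\cos2(B-\alpha)$, so $d_1\le-\Lambda$. For $s>s_1$, we have $-\pa_H\cG=2\Lambda\cos2(A-\alpha)$. By \eqref{after} and \eqref{before}, $d_1\ge\Lambda$ if $t\ge t_*$ and $A\le\frac\pi{10}$, while $d_1\le-\Lambda$ if $t\le t_*$ and $A\ge\frac\pi2-\frac\pi{10}$. On the remaining times $|d_1|\le3\Lambda$, and the integral of $\Lambda$ over these times is at most $2$ by \eqref{cross}. As $\Lambda\ge m/10$, the claim follows.

Differentiating the side condition in \eqref{Heq} shows that, on the curve $t=\Sigma(s)$,
\begin{equation}\label{pstar}
p=p_*(s):=\frac{h_*'-\Sigma'\cG}{1-\Sigma'V}.
\end{equation}
So $|p_*|\le C\nu$ by \eqref{data}. Also $\beta\ge0.9$ on that curve. Duhamel's formula, \eqref{damp} and the bound on $\beta$ in \eqref{slow} now give
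\begin{equation}\label{psup}
|p|\le C(\nu+T)\beta\le C\nu\beta.
\end{equation}
Then \eqref{Heq} yields $|\pa_tH|\le C(1+|s|)$, with $C$ independent of $C_1$. This is (E5).

\subsubsection*{Bounding $H'$ in $C^{1/2}$}
We first check that
\begin{equation}\label{pstarH}
\loc{p_*}_s\le C\nu.
\end{equation}
Take two points of the curve $t=\Sigma(s)$ whose abscissae differ by $\ell\le2$. Their times differ by at most $C\nu\ell/(1+|s|)$. By (E5) and Lemma \ref{l:vel}(b), this change of time alters $V$ and $\cG$ by at most $C(1+|s|)\ell^{1/2}$. The change of $s$ alters them by at most $C(1+|s|)\ell$. So \eqref{pstarH} follows from \eqref{pstar} and \eqref{data}.

Now take two characteristics $s(t)$ and $\tilde s(t)$, and let $\ell=|s-\tilde s|$ and $q=(p-\tilde p)\ell^{-1/2}$. While $\ell\le1$, equation \eqref{p} gives
\[
\dot q=-\Bigl(d+\frac{\dot\ell}{2\ell}\Bigr)q+\frac{f-\tilde f-(d-\tilde d)\tilde p}{\ell^{1/2}}.
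\]
We have $|\dot\ell|/(2\ell)\le2\eta\Lambda+C$, so \eqref{damp} applies. By Lemma \ref{l:vel} and \eqref{psup},
\[
|f-\tilde f|\le C\beta\ell^{1/2},\qquad|d-\tilde d|\le C(1+m)\ell^{1/2}.
\]
The source term is therefore at most $C\beta(1+\nu m)$.

Suppose that $\ell(t)\le1$. Move from $t$ towards the time $t_*$ of the first characteristic, and stop at the first time $t'$ at which $\ell=1$ or $t'=t_*$. We claim that $|q(t')|\le C\nu\beta$. If $\ell=1$, this is \eqref{psup}. Otherwise, the second characteristic meets the curve $t=\Sigma(s)$ within a time $C\nu\ell/(1+|s|)$ of $t_*$. During that time $\tilde s$ and $\tilde p$ change by at most $C\nu\ell$, and the claim follows from \eqref{pstarH}.

Duhamel's formula, \eqref{damp} and \eqref{slow} then give
\[
\frac{|q(t)|}{\beta(s(t),t)}\le C\nu+C\Bigl|\int_{t'}^t(1+\nu m)\exp\Bigl(-\frac1{20}\Bigl|\int_{t''}^tm\Bigr|\Bigr)dt''\Bigr|\le C\nu.
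\]
Together with \eqref{psup}, this proves $\loc{H'}_s\le C\nu\beta$. So (E4) holds for $N_0$ large.

\subsubsection*{Bounding $D$}
Let $s\ge N(t)$. If $t\ge\Sigma(s)$, then $|D|\le\frac\pi2+4\eta\le2w$ by \eqref{wbig}. It remains to treat the times $t<t_*$ on a characteristic $\dot s=V_+$; there $\beta=w$. From \eqref{A} and \eqref{B},
\[
\dot D=2\Lambda\sin(A+B-2\alpha)\sin D+\im(\cR_+-\cR_-)-(V_+-V_-)B'.
\]
By \eqref{before} and (E1), we have $|D|\le\frac\pi4+2\eta$ and $\frac\pi4-6\eta\le A+B-2\alpha\le\frac\pi2+8\eta$. So the first term has the sign of $D$, and its modulus is at least $\Lambda|D|$. By Lemma \ref{l:vel} and (E4) for $H$, the other two terms are bounded by $(C+3\eta\Lambda)w$. If $|D|=2w$ at some time, then
\[
\frac d{dt}|D|\ge\Lambda w>2\dot w,
\]
by \eqref{slow}. Since $|D|<2w$ at time $t_*$, it follows that $|D|\le2w$ for $t<t_*$. This proves (E3), so $H\in\cE$.

\subsubsection*{Continuity}
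If $h_n\to h$ in $\cE$, then $V_n\to V$ and $\cG_n\to\cG$ locally uniformly, by Lemma \ref{l:vel}(b). These functions are locally Lipschitz in $(s,H)$, uniformly in $n$. The characteristics therefore converge, and so do their crossing times, by transversality. Hence $H_n\to H$ pointwise, and locally uniformly because $\cE$ is compact. Proposition \ref{p:map} is proved.

\subsection{Proof of Theorem \ref{thm2}}

By the Schauder--Tychonoff theorem, the map of Proposition \ref{p:map} has a fixed point $h\in\cE$. It solves \eqref{heq}, so $\Omega(t)=P(t)\Omega_{h(\cdot,t)}$ is a vortex patch on $[0,T]$. By (E4), its boundary is locally $C^{1,1/2}$ away from $\pm P(t)$. By symmetry, it suffices to study $\pa\Omega_h$ near the point $1$. There it consists of the two arcs $1-2e^{-s-ih_\pm(s)}$, whose tangents pointing towards $1$ have arguments $-h_\pm+\arctan h_\pm'$.

Let $t\le T'<T$. By \eqref{g}, we have $\beta(s,t)\le C_{T'}e^{-\gamma(s)}e^{-\sqrt s/50}$, so
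\[
\beta(s,t)+\int_s^\infty\beta(\sigma,t)\,d\sigma\le C_{T'}e^{-\gamma(s)}.
\]
By (E4), the two tangents have limits as $s\to\infty$. By (E3), these limits are opposite, so the boundary is $C^1$. At distance $r$ from the point $1$, its tangent differs from the tangent at $1$ by at most $C_{T'}\mu(r)$.

This bounds the oscillation of the tangent between two points whose distance $\rho$ is comparable to their larger distance $r$ from $1$. If instead $\rho\ll r$, the points lie on the same arc. Then (E4) bounds the oscillation by $C_{T'}\mu(r)(\rho/r)^{1/2}$, which is at most $C_{T'}\mu(\rho)$ since $\gamma'\le\frac12$. This proves (i).

For $s\ge s_*$, formula \eqref{Flocal} below gives $|\cF(s)|\le\|\nabla u(t)\|_{L^\infty}+C$. Taking $s\ge N(t)$ in \eqref{split} and using Lemma \ref{l:strain}, we get
\[
\|\nabla u(t)\|_{L^\infty}\ge N(t)/10-C.
\]
Now $N(t)\to\infty$ as $t\to T$, and $\int_0^tN=g(N(t))-g(N_0)\to\infty$. This proves (ii).

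At time $T$, the side condition gives $h_-=-\frac\pi4$ for $s\ge1$. By (E2) and \eqref{g},
\[
\Bigl|h_+-\frac\pi4\Bigr|\le2\eta+w(s,T)\le2\eta+e^{-\sqrt s/50}.
\]
Since $3\eta<\varepsilon$ and $|h_\pm'|\le\eta$, we obtain (iii). \qed

\appendix

\section{The velocity on the boundary}

We prove Lemma \ref{l:vel}, starting from a standard commutator estimate.

\begin{lem}\label{l:comm}
Let $G(s,\sigma)$ vanish for $|s-\sigma|\ge2$, and assume that
\[
|G|\le1,\qquad|G(s,\sigma)-G(s,s)|\le|s-\sigma|^{1/2},\qquad|\pa_sG|\le|s-\sigma|^{-1/2}.
\]
Then $If(s)=\int G(s,\sigma)\frac{f(\sigma)-f(s)}{s-\sigma}\,d\sigma$ satisfies $\loc{If}_s\le C\|f\|_{C^{1/2}([s-4,s+4])}$.
\end{lem}

\begin{proof}
Normalize the norm of $f$ to be $1$. The bound on $|If|$ is immediate. Let $|s-\tilde s|=\ell\le\frac12$ and $\kappa=G/(s-\sigma)$. The region $|\sigma-s|\le2\ell$ contributes $O(\ell^{1/2})$ to $If(s)$ and to $If(\tilde s)$. The rest of their difference is
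\[
\int_{|\sigma-s|>2\ell}\bigl(\kappa(s,\sigma)-\kappa(\tilde s,\sigma)\bigr)\bigl(f(\sigma)-f(\tilde s)\bigr)d\sigma+\bigl(f(\tilde s)-f(s)\bigr)\int_{|\sigma-s|>2\ell}\kappa(s,\sigma)\,d\sigma.
\]
The first term is $O(\ell^{1/2})$ because $|\pa_s\kappa|\le C|s-\sigma|^{-2}$. The last integral is bounded, as one sees by subtracting $G(s,s)/(s-\sigma)$ on $|s-\sigma|\le2$.
\end{proof}

The hypotheses hold, up to a constant, if $G$ is a smooth function of $s-\sigma$ and of the difference quotient $(z(s)-z(\sigma))/(s-\sigma)$ of a $C^{1,1/2}$ function $z$, cut off in $s-\sigma$.

We also use the following identity. Let $k$ be smooth except for logarithmic singularities, and let $z$, $\zeta$ be $C^{1,1/2}$ arcs, possibly equal. Assume that $\zeta$ is closed or that $k$ decays at its ends. Then
\begin{equation}\label{ident}
\frac d{ds}\int k(z(s)-\zeta)\,\zeta'\,d\sigma=2i\int(\pa_{\overline W}k)(z(s)-\zeta)\,\im\bigl(\overline{z'(s)}\,\zeta'(\sigma)\bigr)\,d\sigma.
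\end{equation}
For smooth $k$, differentiate and add $z'(s)\int\pa_\sigma[k(z(s)-\zeta(\sigma))]\,d\sigma=0$. The general case follows by regularizing the logarithm. Indeed, the last factor in \eqref{ident} is $O(|s-\sigma|^{1/2})$ at the singularity.

\begin{proof}[Proof of Lemma \ref{l:vel}(a)]
Apply \eqref{ident} to \eqref{contour}. Near $\sigma=s$, the factor $\im(\overline{z'(s)}z'(\sigma))$ is linear in $z'(\sigma)-z'(s)$, with $C^{1/2}$ coefficients depending on $s$. So Lemma \ref{l:comm} bounds $\cF$ in $C^{1,1/2}([-s_*-5,s_*+5])$. This proves the assertion for $s\le s_*+3$, where $\beta$ is bounded below.

Let now $s\ge s_*+2$. Put $Z_\pm(\sigma)=\sigma+ih_\pm(\sigma)$, and let $Z=s+i\vartheta$ be either $Z_+(s)$ or $Z_-(s)$. With $y=2e^{-Z}$ and $u=u_{\Omega_h}$, the pull-back of $v$ at $Z$ is
\begin{equation}\label{Flocal}
\frac{u(1-y)-u(1)}y+u(1).
\end{equation}
Call a pair of functions of $s$, one for each branch, \emph{negligible} if it obeys the bounds claimed for $\cR_\pm$. We have $|e^{2ih_+}-e^{2ih_-}|\le2|\delta|$, $e^{-s/4}\le\beta(s)$, and $\beta(|\sigma|)\le\beta(s)e^{|s-\sigma|/4}$ for all real $\sigma$. In particular, $c_1+c_2e^{2i\vartheta}$ is negligible if $c_1,c_2$ are bounded constants.

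The part of $\pa\Omega_h$ outside the two arcs $\Psi(Z_\pm(\sigma))$, $\sigma\ge s_*$, contributes to $u(1-y)-u(1)$ a smooth function of $y$ vanishing at $0$. After division by $y$, it has the form $c_1+c_2e^{2i\vartheta}+O(e^{-s})$, with the same bound on the derivatives of the error in $(s,\vartheta)$. It is therefore negligible. By \eqref{contour}, the two arcs contribute
\[
\frac1{2\pi}\sum_\pm\pm\int_{s_*}^\infty k(Z-Z_\pm)\,Z_\pm'\,d\sigma,\qquad k(W)=e^W\log|1-e^{-W}|.
\]
We split
\[
k(W)=-\tfrac12\chi(\re W)\bigl(1+e^{2i\im W}\bigr)+k_0(W).
\]
The function $k_0$ has logarithmic singularities on $2\pi i\mathbb Z$. Away from them, it and its derivatives are $O(e^{-|\re W|/2})$.

Let $E=e^{-2ih_+}-e^{-2ih_-}=-i(e^{-2ia}+e^{-2ib})$, so that $\loc{E}_s\le C\beta(s)$. This also gives the bound on $\cS'$. The first part of $k$ contributes
\[
-\frac{e^{2i\vartheta}}{4\pi}\int_{s_*}^\infty\chi(s-\sigma)E\,d\sigma-\frac1{4\pi}\int_{s_*}^\infty\chi(s-\sigma)\,\pa_\sigma\Bigl(i\delta-\frac12e^{2i\vartheta}E\Bigr)d\sigma.
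\]
The first term equals $ie^{2i\vartheta}\overline{\cS(s)}$, up to a term $c_2e^{2i\vartheta}$ and $e^{2i\vartheta}$ times a local average of $E$. After an integration by parts, the second term consists of a term $c_1+c_2e^{2i\vartheta}$ and of local averages of $\delta$ and $E$, the latter multiplied by $e^{2i\vartheta}$. All these corrections are negligible.

It remains to treat $k_0$. Extending the integrals to $\R$ costs $O(e^{-s/2})$ in $C^{1,1/2}$, so we consider
\[
J(s)=\sum_\pm\pm\int_\R k_0(Z-Z_\pm)\,Z_\pm'\,d\sigma.
\]
This vanishes if $h_\pm$ are constants with $h_+-h_-=\pi$. Indeed, $k-k_0$ is $i\pi$-periodic, and
\[
\int_\R\bigl(k(\sigma)-k(\sigma+i\pi)\bigr)\,d\sigma=\int_0^\infty\log|1-r^{-2}|\,dr=0.
\]
Compare $h_\pm$ with the pair of such constants that passes through $Z$. The functions and their derivatives differ by at most $C\beta(s)e^{|s-\sigma|/4}$. On the branch containing $Z$, the functions differ by at most $C\beta(s)|s-\sigma|$ near $\sigma=s$. On the other branch, $|\im(Z-Z_\pm)|\in[\frac\pi4,\frac{7\pi}4]$, so no singularity is met. Hence $|J(s)|\le C\beta(s)$.

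Finally, \eqref{ident} gives
\[
J'(s)=2i\sum_\pm\pm\int_\R(\pa_{\overline W}k_0)(Z-Z_\pm)\bigl(h_\pm'(\sigma)-\vartheta'(s)\bigr)\,d\sigma.
\]
Near $W=0$ we have $\pa_{\overline W}k_0=e^W/(2(e^{\overline W}-1))$. So Lemma \ref{l:comm} applies to the singular part, with $f=\vartheta'$. The remaining kernel is Lipschitz in $s$ and decays like $e^{-|s-\sigma|/2}$. Thus $\loc{J'}_s\le C\beta(s)$, and $J$ is negligible.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:vel}(b)]
Let $\kappa=(1+|s|)e$. Since $|\cF|+|\cS|\le C(1+|s|)$, we may assume $\kappa\le1$, and we must prove the bound $C(1+|s|)\kappa^{1/2}$. For $\cS$ it is immediate.

The symmetric difference of $\Omega_h$ and $\Omega_{\tilde h}$ has area at most $Ce$, so their velocities differ by at most $Ce^{1/2}$ in $L^\infty$. Since the velocities are log-Lipschitz, this settles the case $|s|\le s_*$.

For $|s|\ge s_*$, we use the symmetry and \eqref{Flocal}. Written as an area integral over the points $1-\xi$ of the patch, the quotient in \eqref{Flocal} has a kernel bounded by $C|\xi|^{-1}|\xi-y|^{-1}$. The symmetric difference occupies a fraction at most $C(1+j)e$ of the $j$-th dyadic annulus centered at $1$. The annuli with $|\xi|\gg|y|$ contribute $C(1+|s|)\kappa$ in total, those with $|\xi|\ll|y|$ contribute $C\kappa$, and those with $|\xi|\approx|y|$ contribute $C\kappa^{1/2}$. Lastly, the point $y$ itself moves by at most $C\kappa|y|$. By the log-Lipschitz bound, this changes \eqref{Flocal} by at most $C\kappa(1+|s|+\log(1/\kappa))$. Adding these estimates completes the proof.
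\end{proof}

\end{document}
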